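# The limit shape and the patches of the single-source Abelian sandpile

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the single-source Abelian sandpile on $\mathbb Z^2$ has a convex limit shape with $C^1$ boundary. The boundary contains exactly four line segments, and it is not $C^{1,\alpha}$ for any $\alpha>0$. Up to a null set, the interior consists of open patches carrying the periodic patterns of Levine, Pegden and Smart, together with a boundary layer in which the density is not locally constant.

## 1. Introduction

Put $N$ grains at the origin of $\mathbb Z^2$. A site with at least four grains topples by sending one to each neighbour. Let $s_N$ be the final configuration, $v_N$ the number of topplings at each site, and $T_N=\{v_N>0\}$.

**Previous results.** Pegden and Smart [PS13] proved that $N^{-1}v_N(\sqrt N x)$ converges to a function $u$, and that $s_N(\sqrt Nx)$ converges weakly-$*$ to a density $s$. Levine, Pegden and Smart [LPS17] identified the equation satisfied by $u$. It is governed by an Apollonian packing, each disc $D$ of which determines a matrix $A_D$ and a periodic pattern.

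Piecewise quadratic solutions were constructed in [LPS16], where the global geometry of $s$ is called "a considerable challenge". By [PS20], the pattern of $D$ appears in any open set where $D^2u=A_D$. That such sets fill the sandpile near the origin has been an empirical observation [LPS17, §1.4].

For the shape, inner and outer disc bounds are in [LP], and the boundary of $\{u>0\}$ is Lipschitz [AS]. Holroyd et al. [HLMPPW] asked whether the shape is a regular dodecagon. The strongest results are from 2026.

- Shmalo [Sh], as reported in [Ka], showed that a convex polygonal limit would need more than twelve vertices.
- Kalinin [Ka] showed that every subsequential limit of $T_N/\sqrt N$ has a straight boundary segment on each half-axis, and so is not a disc.

To my knowledge, convergence of $T_N/\sqrt N$, convexity, differentiability, and whether the shape is a polygon were all open.

**New results.** Let $K$ be the closure of $\{u>0\}$.

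**Theorem 1.**

(a) *$K$ is convex. For every $\varepsilon\in(0,1)$ and all large $N$,*
$$(1-\varepsilon)\sqrt N K\cap\mathbb Z^2\subset T_N\subset(1+\varepsilon)\sqrt NK .$$

(b) *$\partial K$ is a $C^1$ curve.*

(c) *$\partial K$ contains exactly four maximal line segments. They are perpendicular to the coordinate axes.*

(d) *Suppose the normal at $x\in\partial K$ is parallel to $(2k+1,\pm1)$ or $(\pm1,2k+1)$, with $k\ge0$ an integer. Along a boundary arc of small length $t$ starting at $x$, the normal turns by at least $c_k/\log(1/t)$, where $c_k>0$. In particular $\partial K$ is not $C^{1,\alpha}$ for any $\alpha>0$.*

The existence of the four segments is Kalinin's theorem, and we obtain another proof of it. The twelve points in (d) with $k=0,1$ are presumably the apparent vertices of the dodecagon seen in simulations.

Call a disc of the packing a *bulk disc* if it lies in $\{|z|>2\}$. The packing and the matrices $A_D$ are recalled in §2.

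**Theorem 2.** *We have $u\in C^{1,1}_{\rm loc}(\mathbb R^2\setminus\{0\})$. Up to a null set, $K$ is the disjoint union of a set $\mathcal L$ and of possibly empty open sets $P_D$, indexed by the bulk discs, such that:*

(a) *$D^2u=A_D$ on $P_D$. For every ball $B\subset P_D$ and every $R$, the proportion of sites of $\sqrt NB$ at which $s_N$ agrees with a translate of the pattern of $D$ out to distance $R$ tends to $1$.*

(b) *$P_D\neq\varnothing$ for the unit discs centred at $\pm3$. Thus $s=3$ on a nonempty open set.*

(c) *$\mathcal L$ has positive area and avoids a neighbourhood of the origin. It is a union of segments with one end on $\partial K$. Along almost every one of them, $s$ decreases strictly to $2$ as one moves inward.*

We do not obtain a closed formula for $\partial K$, and we do not determine which of the other $P_D$ are nonempty.

**Method.** We take the Hessian as the independent variable. This hodograph transform turns approximations of the free boundary problem into linear Riemann–Hilbert problems on a two-sheeted surface. A degree count shows that their solutions are homeomorphisms onto convex sets. The fine structure then comes from the way the circle $|z|=2$ crosses the packing.

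The two-sheeted picture was proposed heuristically by Ostojic [O], and was used on another lattice by Dhar, Sadhu and Chandra [DSC]. Lemma 5 adapts Schramm's transboundary length–area method [Sc].

## 2. Preliminaries

Identify $\mathbb R^2$ with $\mathbb C$. Write $x\cdot y$ for the inner product and $|U|$ for area. Constants in $\lesssim$ and $O(\cdot)$ never depend on the approximation index $j$. Standard facts on quasiregular maps can be found in [AIM].

For a symmetric matrix $A$ put $z(A)=A_{11}-A_{22}-2iA_{12}$. If $w$ has Hessian $A$, then $g=4\partial w=2(w_1-iw_2)$ satisfies
$$dg=z(A)\,dx+(\operatorname{tr}A)\,d\bar x. \tag{2.1}$$

The packing is the union of the Apollonian packings of the strips $2k\le\operatorname{Re}z\le2k+2$ whose unit discs are centred at $2k+1+2il$, for $k,l\in\mathbb Z$. Its open discs $D(c,r)$ cover almost all of the plane [KS]. They include the Ford discs $D(2k\pm q^{-2}+2ip/q,\,q^{-2})$.

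For $D=D(c,r)$, let $A_D$ be the matrix with $z(A_D)=c$ and trace $2+r$. Set $f(z)=r-|z-c|$ on each disc, and $f=0$ elsewhere. Let $\Phi=-\frac1{2\pi}\log|x|$. We use three published results.

**(F1)** [LPS17] The closure of the set of stabilizable Hessians is
$$\Gamma=\{A:\operatorname{tr}A\le 2+f(z(A))\}.$$

**(F2)** [PS13] The convergence to $u$ is locally uniform off $0$, the sets $T_N/\sqrt N$ are bounded, and $\Delta u=s-\delta_0$. Moreover $u$ is the least nonnegative function such that $u-\Phi$ is continuous, $\Delta(u-\Phi)\le3$, and $D^2u\in\Gamma$ off $0$ in the viscosity sense.

**(F3)** [LPS16, §2.3] If $D^2w\in\Gamma$ and $D^2w'\in\overline{\Gamma^c}$ in the viscosity sense in a bounded open set, and both functions are continuous on its closure, then $w'-w$ attains its maximum on the boundary. For $C^{1,1}$ functions, elliptic inequalities that hold almost everywhere hold in the viscosity sense (see also [Bo]).

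**Edge discs.** For $k\ge1$ let
$$Y_k=D(2-k^{-2}+2i/k,\;k^{-2}).$$
These discs satisfy $|c|^2=4+r^2$, so they are orthogonal to the circle $|z|=2$. The discs $Y_k$ and $Y_{k+1}$ touch on that circle, at
$$\tau_k=\frac{(2k+1+i)^2}{2k^2+2k+1}.$$
At $\tau_0=2i$ the disc $Y_1$ touches its mirror image. We call the $Y_k$ and their reflections in the axes *edge discs*. Their closures cover $\{|z|=2\}\setminus\{\pm2\}$. Every other disc is therefore a bulk disc or lies in $\{|z|<2\}$.

**The double cover.** From now on everything in the $z$-plane is lifted to the double cover with coordinate $\zeta=z^{-1/2}$, to which we add the point $\zeta=0$. The two lifts of a disc count as different discs. The set $P_D$ in Theorem 2 will be the union of the sets attached to the two lifts. We put
$$\varphi=\arg z\in\mathbb R/4\pi\mathbb Z,\qquad n=e^{-i\varphi/2}=\zeta/|\zeta|,\qquad E=\{|z|\ge2+f(z)\}.$$
Lengths and areas on the cover are measured in the coordinate $z$.

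## 3. Approximate solutions from a linear problem

Enumerate the bulk and edge discs. For $j\ge2$, define $f_j$ on the first $j$ of them as follows, and set $f_j=0$ elsewhere.

- In a bulk disc $D(c,r)$, put $f_j=((1-1/j)r-|z-c|)_+$. We call $D(c,(1-1/j)r)$ the *hole* of this disc.
- In an edge disc $D(c,r)$, put $f_j=\int_{|z-c|}^r\kappa_j$. Here $\kappa_j:[0,r]\to[0,1)$ is smooth, vanishes near $0$ and $r$, and tends to $1$ on $(0,r)$.

Then $0\le f_j\le f$ and $f_j\to f$ locally uniformly.

Let $E_j=\{|z|\ge2+f_j\}\supset E$. Along rays from $0$, the function $|z|-f_j$ is nondecreasing, and it has positive derivative off the closed holes. On the closed holes it exceeds $2$. So $E_j$ is a closed Jordan domain in the $\zeta$-plane, bounded by a smooth radial graph $\gamma_j$. Let $S_j$ be $E_j$ minus the open holes.

We seek $b$ on $S_j$ satisfying three conditions.

**(L1)** $db=-X\,dz-\bar X\,df_j$ for some function $X$.

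**(L2)** $\zeta b$ is smooth on $S_j$ and real on $\gamma_j$.

**(L3)** On the circle $z=c+re^{i\theta}$ of each hole, $b=b_D-2ire^{i\theta/2}h(\theta)$ for a constant $b_D\in\mathbb C$ and a real function $h$ with $h(\theta+2\pi)=-h(\theta)$.

In this section $r$ denotes the radius of the hole.

**Proposition 3.** *There is a solution $(b_j,X_j)$ such that $X_j$ extends to an orientation-preserving homeomorphism of $E_j$ onto a convex body $K_j$. It sends $z=\infty$ to $0$, and each point of $\gamma_j$ to the point of $\partial K_j$ with outer normal $n$.*

*There is also a function $u_j\ge0$ in $C^{1,1}_{\rm loc}(\mathbb C\setminus\{0\})$, vanishing off $K_j$, with $2\le\Delta(u_j-\Phi)\le3$ on $K_j$. Its derivative $g_j=4\partial u_j$ satisfies*
$$g_j(X_j)=zX_j+(2+f_j)\bar X_j+b_j\quad\text{on }S_j, \tag{3.1}$$
$$g_j(x)=cx+(2+r)\bar x+b_{D,j}\quad\text{on }P_{D,j}, \tag{3.2}$$
*where $P_{D,j}$ is the image of the closed hole of $D$. Almost everywhere in $K_j$, $\Delta u_j=2+f_j(z(D^2u_j))$ and $\det D^2u_j<0$.*

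*Proof.* We drop the index $j$.

*Step 1: existence.* Condition (L1) says $b_z=-X-f_z\bar X$ and $b_{\bar z}=-f_{\bar z}\bar X$. On $S$ the function $f$ is smooth and $\sup|f_z|<\frac12$. So the first equation determines $X$, and the second is a real-linear Beltrami equation that forces $|b_{\bar z}|\le\mu|b_z|$ with $\mu<1$. For $\beta=\zeta b$ it is a smooth first-order elliptic system, equal to $\bar\partial\beta=0$ near $\zeta=0$.

When all $b_D$ vanish, the boundary conditions confine $\beta$ to a smoothly varying real line. Such a condition is elliptic. Indeed, take a periodic, decaying solution of the frozen half-plane problem with boundary values in a line. Its Jacobian has integral zero, so it vanishes.

Hence the problem is Fredholm and its solutions are smooth [Hö, §20.1]. Replacing $f$ by $tf$ in (L1), for $0\le t\le1$, shows that its index is that of $\bar\partial$. By Riemann–Roch [MS, Theorem C.1.10], this is the Euler characteristic plus the Maslov index. With $q$ holes it equals $(1-q)-q$, because each hole's line turns by $-\pi$ in the boundary orientation. Freeing the $b_D$ adds $2q$ real parameters and raises the index to $1$.

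So there is a nonzero solution. It has $b\not\equiv0$, since $b\equiv0$ forces $b_D=0$ in (L3). By (L2), $b$ is not constant, so $X\not\equiv0$. Near $\zeta=0$, the function $X=\frac12(\zeta^2\beta'-\zeta\beta)$ is holomorphic, and it vanishes at $\zeta=0$.

*Step 2: boundary values.* On $\gamma$ write $b=-2|z|e^{i\varphi/2}H$ with $H$ real, and put $\alpha=-\varphi/2$. Apply (L1) along $\gamma$, where $df=d|z|$, and along the circles of the holes. This gives
$$X=e^{i\alpha}(H+iH_\alpha),\qquad zX+|z|\bar X+b=0\qquad\text{on }\gamma, \tag{3.3}$$
$$X=e^{-i\theta/2}(2h'+ih),\qquad X_\theta=e^{-i\theta/2}(2h''+h/2)\qquad\text{on each circle}. \tag{3.4}$$

*Step 3: injectivity.* Differentiating (L1) gives
$$X_{\bar z}+f_z\overline{X_z}-f_{\bar z}\overline{X_{\bar z}}=0. \tag{3.5}$$
So $X$ is quasiregular and nonconstant in the interior of $S$. It is therefore open, discrete and orientation-preserving there. It is not constant on any boundary arc, since extending it by that constant would give a quasiregular map that is not discrete.

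Near the circle of a hole, $X$ is holomorphic. By (3.4) and reflection, it continues analytically across the circle. In particular it is finite-to-one on the circle.

Extend $X$ harmonically into each hole, as $F_1(w)+\overline{F_2(w)}$ with $w=(z-c)/r$. By (3.4), $wX_\theta=\overline{X_\theta}$ on $|w|=1$. This says that $Q=wF_1'-F_2'$ satisfies $wQ=-\bar Q$ there, so $Q=0$. Hence $|F_2'|=|w||F_1'|$, and $X$ is open, discrete and orientation-preserving in the holes too.

Take $p\notin X(\gamma)$ and put $H_p=H-p\cdot e^{i\alpha}$. Then $X-p=e^{i\alpha}(H_p+iH_p')$ on $\gamma$. The curve $H_p+iH_p'$ crosses the imaginary axis only clockwise. So if $H_p$ has $k$ zeros, the winding number of $X(\gamma)$ about $p$ is
$$1-k/2\le1. \tag{3.6}$$
Thus every point outside the null set $X(\partial S)$ has at most one preimage.

The fibres of $X$ in the interior of $E_j$ are countable. So each interior point is the centre of arbitrarily small discs whose boundaries miss its fibre. On such a disc the degree at the image of the centre is positive, because nearby values outside $X(\partial S)$ are attained. It follows that $X$ is open and injective in the interior.

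By (3.6), the image of $X$ is the closure of $\{p:H_p>0\}\cup\{p:H_p<0\}$. One of these two sets is empty, because $\int H_p\,d\alpha$ does not depend on $p$. After changing the sign of $b$ if necessary, the image is the convex body
$$K_j=\{p:\ p\cdot e^{i\alpha}\le H(\alpha)\text{ for all }\alpha\}.$$
By (3.3), $H$ is its support function and $X|_\gamma$ gives its support points. If two of these coincided, $X$ would be constant on an arc of $\gamma$. So $X$ is a homeomorphism.

*Step 4: the potential.* Define $g$ by (3.1) and (3.2), with $g=0$ off $K_j$. By (L3), (3.3) and (3.4), $g$ is continuous off $0$. By (L1) and the chain rule for quasiconformal maps, $dg=z\,dx+(2+f)\,d\bar x$ in the interior of $X(S)$. The pieces meet along finitely many rectifiable curves, so $g$ is locally Lipschitz off $0$.

Since $X$ has a simple zero at $\zeta=0$, the function $g-2\bar x$ has at most a simple pole at $0$. Hence $\bar\partial g=a-M\delta_0$, where $2\le a\le3$ on $K_j$ and $a=0$ elsewhere. As $g$ has compact support, $M=\int a>0$. Scale $b$ so that $M=1$, and put $u_j=\Phi-\Phi*a$.

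Liouville's theorem gives $4\partial u_j=g$, and so $u_j=0$ off $K_j$. The claims about the Hessian follow from (2.1). In the interior of $K_j$, its smaller eigenvalue $\frac12(\Delta u_j-|z(D^2u_j)|)$ is locally uniformly negative. So $u_j$ has no interior minimum, and $u_j\ge0$. ∎

Since $\int a=1$, we have $|K_j|\le\frac12$. By (F2), $u\le u_j$, so $K_j$ contains $K$ and hence a fixed ball. Being convex, the $K_j$ are uniformly bounded.

For $z=c+re^{i\theta}$ on the circle of a hole, define the line
$$L(z)=\{p:\operatorname{Im}(e^{i\theta/2}p)=h(\theta)\}.$$
It passes through $X_j(z)$ with direction $e^{-i\theta/2}$. Let $p(z,z')=L(z)\cap L(z')$. For $p\in L(z)$, condition (L3) reads $b_j(z)=b_{D,j}-(z-c)p+r\bar p$. Therefore
$$p(z,z')=-\frac{b_j(z')-b_j(z)}{z'-z}=\frac1{z'-z}\int_z^{z'}X_j\,dz, \tag{3.7}$$
where the integral is taken along either arc.

**Lemma 4.** *The set $P=P_{D,j}$ has the following properties.*

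(a) *It contains the segment from $X_j(z)$ to $p(z,z')$, for all $z\ne z'$.*

(b) *Its perimeter is $O(1)$.*

(c) *$\int_0^{2\pi}|X_j-x_D|^2\,d\theta\le5|P|$ for some point $x_D$.*

*Proof.* Put $h_p=h-\operatorname{Im}(e^{i\theta/2}p)$, so that $X_j-p=e^{-i\theta/2}(2h_p'+ih_p)$.

(a) Suppose $p\notin\partial P$ and $h_p$ has $k$ zeros in $[0,2\pi)$. As in (3.6), $\partial P$ winds $(k-1)/2$ times about $p$. So $P$ contains every point that lies on two of the lines. Now let $z'$ move continuously to $z$.

(b) By injectivity, the zeros of $X_j'$ on the circle are simple. Each is an outward cusp of $P$. Away from the cusps the tangent turns monotonically, by $-\pi$ in total. The turning tangent theorem then gives exactly three cusps. So $\partial P$ consists of three convex arcs in $K_j$.

(c) Choose $x_D$ so that $h_{x_D}$ has no Fourier modes $e^{\pm i\theta/2}$. Then $|P|=\int(h_{x_D}'^2-h_{x_D}^2/4)$, while the integral in (c) is $\int(4h_{x_D}'^2+h_{x_D}^2)$. Compare these on the modes $e^{ik\theta/2}$ with $|k|\ge3$. ∎

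Suppose a curve crosses a hole from $z$ to $z'$. To *reroute* it, replace the crossing by the path in the closed hole that $X_j$ maps onto the broken line $X_j(z),\,p(z,z'),\,X_j(z')$. This does not change winding numbers about points outside the holes crossed. Since $X_j$ is a homeomorphism, the image of a rerouted Jordan curve surrounds the images of all such enclosed points.

**Lemma 5.** *Let $\sigma_t$ be arcs of parallel lines or of concentric circles, indexed by distance. Suppose they lie in $\{|z|>2\}$, avoid the edge discs, and do not end inside holes. Let $\lambda_j(t)$ be the length of the image of the rerouted $\sigma_t$. Let $W$ be the set swept out off the holes, and let $U$ be the union of $W$ and the holes crossed. Then*
$$\int\lambda_j(t)\,dt\ \lesssim\ |W|^{1/2}|X_j(W)|^{1/2}+\sum_{D\text{ crossed}}r_D|P_{D,j}|^{1/2}\ \lesssim\ |U|^{1/2}|X_j(U)|^{1/2}.$$

*Proof.* On $W$ the map $X_j$ is holomorphic, and Cauchy–Schwarz bounds $\int_W|X_j'|$ by the first term.

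The entry and exit points of a given hole are at angles $\theta_0\pm\vartheta$, with $\theta_0$ fixed and $|dt|\le r\,d\vartheta$. Using (3.7) on the shorter arc,
$$|p(z,z')-x_D|\lesssim\min(\vartheta,\pi-\vartheta)^{-1/2}\,\|X_j-x_D\|_{L^2(d\theta)}.$$
By Lemma 4(c), the hole contributes $O(r|P_{D,j}|^{1/2})$. The last inequality is Cauchy–Schwarz. ∎

## 4. Convexity

We first show that
$$X_j(z)\to0\quad\text{as }z\to\infty,\text{ uniformly in }j. \tag{4.1}$$
Consider the disjoint annuli $T-2<|z|<2T+2$ with $T=10\cdot4^l$ and $1\le l\le k$. One of them has an image of area at most $1/k$. By Lemma 5, some rerouted circle $|z|=t$ in it has an image of length $O(k^{-1/2})$. This image surrounds $0$ and the images of all points beyond the annulus. This proves (4.1).

Consequently $D^2u_j$ is bounded off every neighbourhood of $0$, uniformly in $j$.

Fix $t>1$ and $\eta>0$. The function $u^t(x)=t^2u(x/t)$ satisfies $D^2u^t\in\Gamma$. Near $0$ we have $u^t=t^2\Phi+O(1)$ and $u_j=\Phi+O(1)$. So $u_j<u^t$ on a punctured ball independent of $j$.

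On the rest of $K_j$, the Hessian of $u_j+\eta|x|^2$ lies outside $\Gamma$ almost everywhere for large $j$, because $f_j\to f$ locally uniformly. By (F3),
$$u\le u_j\le u^t+O(\eta).$$
Hence $u_j\to u$ and $g_j\to g:=4\partial u$ locally uniformly off $0$, and $u\in C^{1,1}_{\rm loc}$ there. By weak continuity of the determinant, $\det D^2u\le0$ almost everywhere. Note also that $g_j+1/(\pi x)$ is uniformly bounded. So points at which $g_j$ stays bounded stay away from $0$.

*Proof of Theorem 1(a).* Any Hausdorff limit $K'$ of the $K_j$ is convex and contains $K$. In its interior, $\Delta u\ge2$ off $0$, so $\{u>0\}$ is dense in $K'$. Thus $K'=K$. So $K$ is convex and $K_j\to K$.

The function $v_N$ is nonincreasing in $|x_1|$ and in $|x_2|$ [AS, Theorem 4.6]. Therefore $u>0$ throughout the interior of $K$, and the inner inclusion follows.

If $y\in T_N$ and $y'$ is a neighbour of $y$, then $s_N(y)+s_N(y')\ge1$. Indeed, whichever of the two topples last gives the other a grain that it keeps. So $w(y)=v_N(y)+v_N(y+e_1)$ has discrete Laplacian at least $1$ wherever $w>0$, except at $0$ and $-e_1$.

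Suppose $y_0\in T_N$ lies outside $(1+\varepsilon)\sqrt NK$. Take a ball about $y_0$ of radius $c\sqrt N$, with $c=c(\varepsilon)>0$ small. The maximum of $w-|y-y_0|^2/8$ on this ball is positive, and it cannot be attained at an interior site. Thus $w\gtrsim c^2N$ somewhere in the ball. For large $N$ this contradicts (F2). ∎

## 5. Bulk discs in the limit

Extend $b_j$ into each hole by $b_{D,j}-2i\rho e^{i\theta/2}h(\theta)$, where $z=c+\rho e^{i\theta}$. As $X_j$ is bounded, the $b_j$ are uniformly Lipschitz along paths in $E_j$, and they are bounded on $\gamma_j$. Pass to a subsequence such that:

- $b_j\to b$ locally uniformly on $E\setminus\{\infty\}$;
- for each bulk disc $D$, the constants $b_{D,j}$ and the functions $h$ converge;
- each curve $\partial P_{D,j}$ converges uniformly to a rectifiable curve, which Lemma 4(b) allows.

The *patch* $P_D$ is the set of points having a neighbourhood contained in $P_{D,j}$ for all large $j$. The patches are disjoint open subsets of $K$. Off the limit curve, $1_{P_{D,j}}\to1_{P_D}$.

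For $D=D(c,r)$ and $z,z'\in\partial D$, we obtain limiting lines $L_D(z)$ and intersection points
$$p_D(z,z')=-\frac{b(z')-b(z)}{z'-z}.$$
By (3.2) and Lemma 4(a), at all these points and on $P_D$ we have
$$g(x)=g_D(x):=cx+(2+r)\bar x+b_D .$$
In particular $D^2u=A_D$ on $P_D$.

Say that $D$ *reaches* $x$ at $\tau\in\partial D$ if $p_D(\tau,z)\to x$ along some sequence $z\to\tau$ from each side. Then $x\in L_D(\tau)$ and $g_D(x)=g(x)$.

Say that $D$ *collapses* to $x$ if all its lines pass through $x$. Then $x$ is the only point that $D$ reaches. By (4.1),
$$\text{the discs that collapse to a given }x\ne0\text{ form a bounded family.} \tag{5.1}$$

**Lemma 6.** *Suppose $D$ reaches $x$ at $\tau$. Then either $D$ collapses to $x$, or $P_D$ contains an open segment of $L_D(\tau)$ with endpoint $x$.*

*Proof.* Let $\tau$ have angle $\theta_0$. For $z$ with angle $\theta\in(\theta_0,\theta_0+2\pi)$, write $p_D(\tau,z)=x+t(\theta)e^{-i\theta_0/2}$. If $D$ does not collapse, some $t(\theta_1)$ is nonzero.

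Take $t$ strictly between $0$ and $t(\theta_1)$, and put $p=x+te^{-i\theta_0/2}$. Then
$$h_p(\theta)=(t(\theta)-t)\sin\tfrac{\theta-\theta_0}2 .$$
This changes sign at least twice, because $t(\theta)$ comes arbitrarily close to $0$ near both ends of the interval. The sign changes persist for points near $p$ and for large $j$. By Lemma 4(a), $p\in P_D$. ∎

**Lemma 7.** *Bulk discs $D,D'$ tangent at $\tau$ reach a common point at $\tau$. It is the only point where $g_D=g_{D'}$.*

*Proof.* Take $z\in\partial D$ and $z'\in\partial D'$ at distance $t$ from $\tau$, on the same side. Then $|z-z'|=O(t^2)$. Since $b$ is Lipschitz,
$$p_D(\tau,z)-p_{D'}(\tau,z')=O(t).$$
These two points lie on the perpendicular lines $L_D(\tau)$ and $L_{D'}(\tau)$, so both tend to the intersection. Finally, $g_D-g_{D'}$ is injective because $|c-c'|>|r-r'|$. ∎

## 6. Edge discs in the limit

Fix an edge disc $Y=D(c,r)$ and write $z=c+\rho e^{i\theta}$. Put $y(\theta)=r+\operatorname{Re}(\bar ce^{i\theta})$. The arc of $\partial Y$ outside $|z|=2$ corresponds to the interval $I=\{y>0\}$. Inside $Y$, the boundary of $E$ lies on the ellipse $|z|+|z-c|=2+r$, whose polar equation is
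$$\rho=\rho_0(\theta)=\frac{2r}{2+y(\theta)}.$$
On $I$ we have $\rho_0>r/3$ and $1-\rho_0/r\asymp\operatorname{dist}(\theta,\partial I)$.

Both foci lie inside the ellipse, so $\varphi(\theta)=\arg(c+\rho_0e^{i\theta})$ has positive derivative. On the ellipse, $z\cdot e^{i\theta}=y(1-\rho_0/2)$, which is positive on $I$. We may therefore choose the branch with $|\theta-\varphi|<\pi/2$. The difference $\theta-\varphi$ runs from $-\pi/2$ at the start of $I$ to $\pi/2$ at its end.

Let $\xi(\theta)$ be the point of $\partial K$ with normal $n=e^{-i\varphi(\theta)/2}$. It is unique for all but countably many $\theta$. Put
$$d(\theta)=-e^{-i\theta/2},\qquad G(x)=g(x)-cx-(2+r)\bar x,$$
and define $G_j$ in the same way from $g_j$. The direction $d$ makes an angle less than $\pi/4$ with $-n$. Since $g=0$ on $\partial K$ and $|c|<2+r$, the restriction of $G$ to $\partial K$ is given by an invertible real-linear map.

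A *ruling* is a segment from $\xi(\theta)$ in direction $d(\theta)$ on which $G$ is constant. **No ruling meets a patch.** Indeed, $G$ is injective on $P_D$, because $|c_D-c|>|r_D-r|$.

The *spoke* at $\theta\in I$ is the radial segment from $c+re^{i\theta}$ inward to its first point on $\gamma_j$. The radius of its inner end tends to $\rho_0(\theta)$ uniformly.

**Lemma 8.** *The point $\xi(\theta)$ is unique for all $\theta\in I$, and $\xi$ is locally Lipschitz. Put*
$$m=|\xi'|\cos\tfrac{\theta-\varphi}2,\qquad \ell=2m(1-\rho_0/r)\asymp|\xi'|\operatorname{dist}(\theta,\partial I). \tag{6.1}$$
*Then $db=-(\xi+\ell d)\,dz$ along the outer arc of $\partial Y$. For almost every $\theta$, the function $G$ is constant on $[\xi,\xi+\ell d]$.*

*Proof.* Put $U=e^{i\theta/2}\partial_\rho X_j$ and $V=e^{i\theta/2}\rho^{-1}\partial_\theta X_j$. Equation (3.5) becomes $iU=V-\kappa_j\bar V$. The Jacobian of $X_j$ is therefore
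$$J=(1-\kappa_j)(\operatorname{Re}V)^2+(1+\kappa_j)(\operatorname{Im}V)^2,$$
and
$$|U|^2\le2J,\qquad(\operatorname{Im}U)^2\le(1-\kappa_j)J. \tag{6.2}$$
Moreover,
$$\partial_\rho\,G_j(X_j)=2i\rho e^{i\theta/2}\operatorname{Im}U+(f_j-f)\,\partial_\rho\bar X_j .$$
Since $\int J\le\frac12$, both this derivative and $\operatorname{Im}U$ tend to $0$ in $L^1$.

Pass to a further subsequence, common to all edge discs. For almost every $\theta$, we then have, uniformly on the spoke,
$$\operatorname{Im}(e^{i\theta/2}X_j)\to h(\theta):=\operatorname{Im}(e^{i\theta/2}\xi(\theta)),\qquad G_j(X_j)\to G(\xi(\theta)). \tag{6.3}$$
Inserting this into (3.1) gives
$$b=G(\xi(\theta))-2i\rho e^{i\theta/2}h(\theta)\qquad(\rho_0\le\rho\le r). \tag{6.4}$$

Use (6.4) at two values of $\rho$. Since $b$ is Lipschitz, $G(\xi)$ is locally Lipschitz on a set of full measure, and hence so is $\xi$. So $K$ has no side with one of these normals, and (6.4) holds for all $\theta\in I$.

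Now $\xi'=-in|\xi'|$. This gives $\operatorname{Im}(e^{i\theta/2}\xi')=-m$, and $z\xi'+|z|\bar\xi'=0$ for $z$ on the ellipse. Hence
$$\tfrac{d}{d\theta}G(\xi)=-2i\rho_0me^{i\theta/2},\qquad 2h'+ih=e^{i\theta/2}\xi-2m. \tag{6.5}$$
Differentiating (6.4) at $\rho=r$ yields $db=-(\xi+\ell d)\,dz$.

By (6.3), for almost every $\theta$ we have $X_j(c+re^{i\theta})=\xi+\ell_jd+o(1)$, with $\ell_j$ real and bounded. Since $db_j=-X_j\,dz$ on the arc, $\ell_j\to\ell$ weakly-$*$. Thus $\limsup\ell_j\ge\ell$ almost everywhere, and the last claim follows from (6.3). ∎

## 7. The exceptional normals

**Lemma 9.** *Let two edge discs touch at $\tau$. The arc of $\partial K$ with normals within $\delta$ of $n(\tau)$ has length $O(e^{-c/\delta})$, for some $c=c(\tau)>0$.*

*Proof.* Both discs are tangent to the ray from $0$ through $\tau$. Let $\sigma_t$ be the segment joining them that is perpendicular to this ray, at distance $t$ beyond $\tau$. Together with the spokes at its ends, $\sigma_t$ cuts off a neighbourhood $\Omega_j(t)$ of $\tau$ in $E_j$. Put
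$$A(t)=\limsup_j|X_j(\Omega_j(t))|.$$

The segment $\sigma_t$ has length $O(t^2)$. Every disc that it crosses has diameter $O(t^2)$, since inversion at $\tau$ puts such a disc in a fixed strip.

Fix a large $M$. For small $\delta$ put $\eta=M\delta^2$, and let $t$ range over $(\delta+\eta,\delta+2\eta)$. The holes crossed lie in $\Omega_j(\delta+3\eta)\setminus\Omega_j(\delta)$. Together with the segments, they cover an area $O(\delta^2\eta)$. By Lemma 5,
$$\limsup_j\frac1\eta\int\lambda_j(t)\,dt\lesssim M^{-1/2}A(\delta+3\eta)^{1/2}. \tag{7.1}$$

For almost every $t$, the ends of $\sigma_t$ map to $\xi+\ell_jd+o(1)$ and $\tilde\xi+\tilde\ell_j\tilde d+o(1)$, where the tildes refer to the disc with larger $\varphi$. These points lie in $K_j$, so $\ell_j,\tilde\ell_j\ge-o(1)$.

Let $T=-in(\tau)$. As $t\to0$, the direction of $\tilde\xi-\xi$, when this vector is nonzero, tends to $T$. The angles that $\tilde d$ and $-d$ make with $T$ tend to $\pi/4$. Projecting the difference of the two endpoints onto $T$ gives
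$$|\tilde\xi-\xi|+|\ell_j|+|\tilde\ell_j|\lesssim\lambda_j(t)+o(1).$$

So the image of the rerouted boundary of $\Omega_j(t)$ lies in a ball of radius $O(\lambda_j(t))+o(1)$, except for the images of the two spokes. By (6.3), these lie in strips of width $o(1)$ that pass through the ball. Hence
$$|X_j(\Omega_j(\delta))|^{1/2}+|\tilde\xi-\xi|\lesssim\lambda_j(t)+o(1). \tag{7.2}$$

Average over $t$ and use (7.1). For $M$ large, we get
$$A(\delta)\le\tfrac12A(\delta+3M\delta^2)$$
for all small $\delta$. Each iteration lowers $1/\delta$ by at most $3M$, so $A(\delta)=O(e^{-c/\delta})$. Using (7.1) and (7.2) once more bounds the average of $|\tilde\xi-\xi|$ in the same way. Since $t\asymp|\varphi-\arg\tau|$ on each side, the lemma follows. ∎

This proves Theorem 1(d). Lemmas 8 and 9 also show that every segment of $\partial K$ is perpendicular to an axis.

*Proof of Theorems 1(c) and 2(b).* Let $D=D(3,1)$, on the sheet where $n(2)=1$. Suppose that the face of $K$ with normal $1$ is a single point $x_0$. Then the support function of $K$ satisfies $H(n)=x_0\cdot n+o(|n-1|)$.

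The points $2$, $\tau_k$ and $\bar\tau_k$ lie on every $\gamma_j$, so $b=-4\bar nH(n)$ at each of them. Thus
$$b(\tau_k)-b(2)=-(\tau_k-2)(x_0+o(1)),$$
and likewise for $\bar\tau_k$. The radial distance from $\tau_k$ to $\partial D$ is $O(|\tau_k-2|^2)$. Hence $D$ reaches $x_0$ at $2$.

The line $L_D(2)$ is vertical, so it supports $K$ and misses $P_D$. By Lemma 6, $D$ collapses to $x_0$. By Lemma 7, $D(5,1)$ reaches $x_0$ at $4$. Its line there is also vertical, so it collapses too. Continuing along the real axis contradicts (5.1). So the face is a segment, and symmetry gives Theorem 1(c).

The same computation shows that $p_D(2,z)$ accumulates at both ends of this face. So $D$ does not collapse. Lemmas 7 and 6, applied at $4$, give $P_D\ne\varnothing$. The disc $D(-3,1)$ is treated in the same way. ∎

## 8. There are no corners

Suppose $x_0\in\partial K$ has the normals $e^{-i\varphi/2}$ for exactly $\varphi_0\le\varphi\le\varphi_1$, where $\varphi_0<\varphi_1$. By Theorem 1(c), the open interval contains no multiple of $\pi$. Using the symmetries of $K$, we may assume
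$$0\le\varphi_0<\varphi_1\le\pi,\qquad\varphi_0<\pi/2 .$$

The directions from $x_0$ into the interior of $K$ are $d(\psi)=-e^{-i\psi/2}$ with $\varphi_1-\pi<\psi<\varphi_0+\pi$. Call such a $\psi$ *admissible* if some patch contains an open segment from $x_0$ in direction $d(\psi)$.

**Step 1. Every admissible $\psi$ lies in $(-\pi/2,\pi)$.**

If $\varphi_1=\pi$, then $\psi>0$. Otherwise, the values of $\varphi$ slightly above $\varphi_1$ belong to one edge disc. Let $\theta_1\in\bar I$ correspond to $\varphi_1$. For $\theta>\theta_1$, let $w(\theta)>0$ be the arc length from $x_0$ to $\xi(\theta)$. It tends to $0$ as $\theta\downarrow\theta_1$.

We claim that $\ell/w$ is essentially unbounded as $\theta\downarrow\theta_1$. If not, (6.1) gives $w'\lesssim w/\operatorname{dist}(\theta,\partial I)$. If $\theta_1\in I$, Gronwall's inequality then gives $w=0$, which is false. If $\theta_1\in\partial I$, then $w$ is bounded below by a power of $\theta-\theta_1$, contrary to Lemma 9.

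So there are rulings that start at $x_0+w\,d(\varphi_1-\pi)+o(w)$ with $w\to0$, whose directions tend to $d(\theta_1)$, and whose lengths satisfy $\ell/w\to\infty$. They eventually cross any given segment from $x_0$ with $\varphi_1-\pi<\psi<\theta_1$. Rulings miss patches, so every admissible $\psi$ satisfies
$$\psi\ge\theta_1\ge\varphi_1-\pi/2>-\pi/2 .$$

If $\varphi_0>0$, the same argument on the other side gives $\psi\le\varphi_0+\pi/2<\pi$. If $\varphi_0=0$, then $\psi<\pi$ already.

**Step 2. The interval $[\varphi_0,\varphi_1]$ contains some $\arg\tau_k$.**

Otherwise it corresponds to an interval $[\theta_0,\theta_1]\subset I$ of a single edge disc. For small $\varepsilon$, let $\theta^*$ be the essential infimum of $\{\theta>\theta_1:\ell(\theta)\ge\varepsilon\}$. As $\varepsilon\to0$ we have $\theta^*\to\theta_1$, and $w(\theta^*)=o(\varepsilon)$ by (6.1).

So a ruling of length $\varepsilon$ starts on this side of $x_0$, at positive distance $o(\varepsilon)$ from $x_0$, with direction tending to $d(\theta_1)$. There is a similar ruling on the other side, with direction tending to $d(\theta_0)$. Since
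$$\varphi_1-\pi<\theta_0<\theta_1<\varphi_0+\pi,$$
the two rulings cross, at distance $o(\varepsilon)$ from $x_0$. Then $G$ takes the same value at two different points of $\partial K$, which is impossible.

**Step 3. A chain of discs.**

For this $k$ we construct a sequence $(Q_l)_{l\in\mathbb Z}$ of bulk discs with three properties:

- $Q_l$ is tangent to $Q_{l+1}$, and the vector from the centre of $Q_{l+1}$ to that of $Q_l$ lies in the closed first quadrant;
- for $l\ge1$, $Q_l$ is tangent to $Y_{k+1}$, and also to $Y_k$ if $k\ge1$;
- $Q_l$ tends to $\tau_k$ as $l\to+\infty$, and to infinity as $l\to-\infty$.

For $k=0$ and $l\ge1$, take $Q_l=D(2i+l^{-2}+2i/l,\,l^{-2})$. Continue from $Q_1$ with the unit discs centred at $3+4i,\,5+4i,\dots$

For $k\ge1$, let $Q_1$ be the Ford disc to the left of $\operatorname{Re}z=2$ with $p/q=2/(2k+1)$. Let $Q_2,Q_3,\dots$ be the successive discs inscribed in the cusp between $Y_k$ and $Y_{k+1}$. The linear Descartes relation [LPS17, §1.3] gives their centres as
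$$\tau_k+\frac{\tau_k+1/l}{(2k^2+2k+1)(l+1)-1}.$$
Both coordinates decrease with $l$. Continue from $Q_1$ with the Ford discs to the right of $\operatorname{Re}z=2$ having
$$\frac pq=\frac2{2k+1},\ \frac1k,\ \frac1{k-1},\ \dots,\ \frac11,$$
and then with the unit discs centred at $5+2i,\,7+2i,\dots$

**Step 4. The chain collapses.**

By Step 2, one of the edge discs tangent to the chain has an outer arc ending at $\tau_k$ on which $\xi\equiv x_0$. For $k=0$ this uses $\varphi_0<\pi/2$. By Lemma 8, $db=-x_0\,dz$ on that arc.

For large $l$, the disc $Q_l$ touches this arc. The Lipschitz estimate in the proof of Lemma 7 shows that $Q_l$ reaches $x_0$ there. Hence $g_{Q_l}(x_0)=g(x_0)$ for all large $l$. By the uniqueness statement in Lemma 7, $Q_l$ reaches $x_0$ at its tangency with $Q_{l+1}$.

That tangency has angle $\theta\in[\pi,3\pi/2]$ on $\partial Q_l$. By Step 1, no admissible $\psi$ is congruent to $\theta$ modulo $2\pi$. So $Q_l$ collapses to $x_0$, by Lemma 6. By Lemma 7, $Q_{l-1}$ then reaches $x_0$ at its tangency with $Q_l$, and the argument repeats.

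Thus the whole chain collapses to $x_0$, contrary to (5.1). A convex curve without corners is $C^1$, so Theorem 1(b) is proved. ∎

## 9. The interior

Let $\mathcal L$ be the union of all rulings. It misses the patches. It also misses a neighbourhood of $0$, because $g$ is bounded on it.

### 9.1. The patches and rulings have full measure

Let $\mathcal N$ be the set of points of $\operatorname{int}K\setminus\{0\}$ that lie in no patch, on no ruling, and on none of the limit curves of §5. Push Lebesgue measure on $\mathcal N$ forward by $X_j^{-1}$, and let $\nu$ be a weak limit, a measure on $E$. We must show that $\nu=0$.

Each point of $\mathcal N$ eventually leaves each $P_{D,j}$. So for every open set $O$ and every finite family of bulk discs,
$$\nu(O)\le\limsup_j\big|X_j(O\setminus\text{their closed holes})\big|. \tag{9.1}$$
By (4.1) and the bound on $A(\delta)$ in Lemma 9, $\nu$ has no mass at $\infty$ or at the points where edge discs touch.

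We need two facts about an open arc $\omega$ of the circle of a hole.

**(A)** *If $\omega$ has angular length $\varepsilon$ and contains $\theta_0$, then the oscillation of $\operatorname{Im}(e^{i\theta_0/2}X_j)$ on $\omega$ is $O(\varepsilon\operatorname{diam}X_j(\omega))$.*

To see this, let $p$ be the image of the point $\theta_0$. Then $h_p(\theta_0)=0$, and $|2h_p'|\le\operatorname{diam}X_j(\omega)$ by (3.4).

**(B)** *Let $\omega$ be part of the boundary of a Jordan domain lying outside the hole, and let $\Sigma$ be the image of its rerouted boundary. A linear functional that is nonconstant on each line $L(z)$, $z\in\omega$, does not attain its maximum over $\Sigma$ on $X_j(\omega)$.*

Indeed, (3.4) would force $X_j'=0$ at the maximum. Nearby points outside the hole would then be mapped in all directions but one, so some would give larger values. But $\Sigma$ surrounds their images.

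Three parts of $E$ remain.

**(i) Compact sets $Z\subset E\setminus\{\infty\}$ disjoint from the closure of the union of the edge discs.**

Fix a large constant $M$ and let $\delta$ be small. Call a disc *big* if its radius is at least $M\delta$. Let $a\in\delta\mathbb Z^2$ be within $\delta$ of $Z$, and let $2\delta<t<3\delta$. At most two big discs meet $B(a,3\delta)$.

If $B(a,\delta)$ lies in one hole, it contributes nothing to (9.1). Otherwise $B(a,t)$ minus the closed big holes is a Jordan domain. Let $\Sigma$ be the image of its rerouted boundary. Let $\Sigma_0$, of length $\lambda_j(t)$, be the part coming from $\partial B(a,t)$. We claim that
$$\operatorname{diam}\Sigma\lesssim\lambda_j(t).$$

The arcs of big holes have angular length $O(1/M)$. If there are two such arcs, their angles differ by $\pi+O(M^{-1/2})$. After a rotation, the lines of one are therefore nearly horizontal and those of the other nearly vertical. Applying (B) to $\pm x_1\pm x_2$ gives $\operatorname{diam}\Sigma\lesssim\operatorname{diam}\Sigma_0$.

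This proves the claim unless $\Sigma_0$ consists of two arcs. In that case both big arcs join them, and (A) gives
$$\operatorname{diam}\Sigma_0\lesssim\lambda_j(t)+M^{-1/2}\operatorname{diam}\Sigma .$$
The claim follows for $M$ large.

A disc of radius less than $\delta/4$ cannot meet both $B(a,\delta)$ and $\partial B(a,t)$. Apply (9.1), excluding the finitely many larger discs nearby, and then apply Lemma 5. The term involving $W$ tends to zero, because the packing has full measure. The tails of the sum are uniformly small, by Cauchy–Schwarz. So
$$\nu(B(a,\delta))\lesssim\delta^{-2}\Big(\sum r_D|P_D|^{1/2}\Big)^2\lesssim\sum|P_D|,$$
where the sums run over the discs that meet $B(a,3\delta)$ and are not big. Each such disc is counted for boundedly many $a$. Hence
$$\nu(Z)\lesssim\sum_{r_D<M\delta}|P_D|\longrightarrow0\qquad(\delta\to0).$$

**(ii) The points $z=\pm2$.**

We treat $z=2$ on the sheet where $n=1$. For large $k$, draw horizontal segments from the arc $|\theta|\le\pi/4$ of $\partial Y_k$ to the hole of $D(3,1)$. For large $j$, these segments, the holes they cross, and the spokes at their left ends lie in a ball $U_k$ of radius $O(k^{-2})$ about the centre of $Y_k$.

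The balls $U_k$ have bounded overlap. So, given a large $q$, for each large $j$ some $k\in[q,2q]$ has $|X_j(U_k)|\lesssim1/q$. By Lemma 5 and (6.2), one of the spokes, together with its rerouted segment, has an image of length $O(q^{-1/2})$.

Do the same below the real axis, and close the curve along $\gamma_j$ and along the hole of $D(3,1)$. On these last two arcs, $\operatorname{Re}X_j$ varies by $O(1/q)$, by convexity and by (A) respectively. So the enclosed neighbourhood of $2$ maps into a strip of width $O(q^{-1/2})$. By (9.1), $\nu(\{2\})=0$.

**(iii) The limiting spokes $\{c+\rho e^{i\theta}:\rho_0\le\rho\le r\}$, $\theta\in I$, of an edge disc $Y$.**

We claim that for $x\in\mathcal N$, the sequence $X_j^{-1}(x)$ has no limit point on such a spoke. Given this, Fatou's lemma applied to shrinking neighbourhoods shows that every compact union of these spokes is $\nu$-null.

Suppose a subsequence converges to a point of the spoke $\theta_*$, whose outer end is $a$. Put
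$$\Lambda(p)=\operatorname{Im}(e^{i\theta_*/2}p)-h(\theta_*).$$
As in (i), take the part of $B(a,t)$ outside $Y$ and outside the one possible big hole. Adjoin the part of $Y\cap E_j$ between the two spokes that end on $\partial B(a,t)$.

For almost every $t$, Lemma 8 and (6.3) give $\Lambda(X_j)=O(\delta)+o(1)$ on these two spokes and on the arc of $\gamma_j$ between them. As in (i), the average of $\lambda_j(t)$ tends to $0$ when $j\to\infty$ and then $\delta\to0$. The lines of the big hole are nearly perpendicular to $d(\theta_*)$, so (B) applies to $\pm\Lambda$. Thus, for a suitable $t$, $\Lambda(X_j)$ is uniformly small on the enclosed region, off the holes crossed.

Join $X_j^{-1}(x)$ to $\gamma_j$ by paths $\pi_j$ that converge into the spoke $\theta_*$. If a bulk disc is tangent to $Y$ at $a$, choose these paths to avoid its hole. For fixed $\delta$ and large $j$, they miss all the holes crossed above. So $\Lambda(X_j)\to0$ uniformly on $\pi_j$.

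The holes that $\pi_j$ does meet have radius $o(1)$, so (3.1) holds on $\pi_j$ up to $o(1)$. With (6.4), this gives $G_j(X_j)\to G(\xi(\theta_*))$ uniformly on $\pi_j$.

A Hausdorff limit of $X_j(\pi_j)$ is therefore a connected subset of the line $\Lambda=0$ on which $G$ is constant. It contains $x$ and $\xi(\theta_*)$. So $x$ lies on a ruling, a contradiction.

This proves $\nu=0$, and so $|\mathcal N|=0$.

### 9.2. The boundary layer

For each edge disc, the map $(\theta,t)\mapsto\xi(\theta)+t\,d(\theta)$ is locally Lipschitz, and its Jacobian has absolute value $|m-t/2|$. At almost every point of its rulings, $dG$ annihilates $d(\theta)$. Since the Hessian is symmetric, this means
$$dG=\rho\,(e^{i\theta}dx-d\bar x)$$
for some real $\rho$. Differentiating in $\theta$ and using (6.5) gives
$$\rho=\frac{2m\rho_0}{2m-t},\qquad z(D^2u)=c+\rho e^{i\theta},\qquad s=2+r-\rho .$$

We know that $s\ge2$ and $\det D^2u\le0$ almost everywhere in $K$. So $\rho_0\le\rho\le r$, which means $m>0$ and $t\le\ell$. By Lemma 8, $\mathcal L$ therefore agrees up to a null set with the union of the segments $[\xi,\xi+\ell d]$.

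Along these segments $s$ decreases strictly from $2+r-\rho_0$ to $2$. By §8, $\xi$ is not constant, so $|\mathcal L|>0$. This proves Theorem 2(c).

### 9.3. The patterns

Let $o_D$ be the integer-valued function of [LPS17] whose Laplacian is the pattern of $D$. The stability theorem of [PS20, §3] implies the following. Suppose recurrent functions on balls of radius $R\to\infty$ differ by $o(R^2)$ from $o_D$ plus integer affine functions. Then, out to any fixed distance, their Laplacians agree with a translate of the pattern at all but a vanishing proportion of sites.

Here *recurrent* means locally least among integer functions with Laplacian at most $3$. By the least action principle, $v_N$ is recurrent on every ball in $T_N\setminus\{0\}$. On a ball compactly contained in $P_D$, the function $u$ is a positive quadratic polynomial with Hessian $A_D$, so (F2) supplies the required closeness. Exhausting $B$ by such balls gives Theorem 2(a) and completes the proof. ∎

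## References

[AIM] K. Astala, T. Iwaniec, G. Martin, *Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane*, Princeton, 2009.

[AS] H. Aleksanyan, H. Shahgholian, Discrete balayage and boundary sandpile, *J. Anal. Math.* 138 (2019).

[Bo] J.-M. Bony, Principe du maximum dans les espaces de Sobolev, *C. R. Acad. Sci. Paris* 265 (1967).

[DSC] D. Dhar, T. Sadhu, S. Chandra, Pattern formation in growing sandpiles, *EPL* 85 (2009).

[HLMPPW] A. Holroyd, L. Levine, K. Mészáros, Y. Peres, J. Propp, D. Wilson, Chip-firing and rotor-routing on directed graphs, *Progr. Probab.* 60 (2008).

[Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators III*, Springer, 1985.

[Ka] N. Kalinin, Straight boundary segments in the limiting shapes of Abelian sandpiles, arXiv:2611.38060 (2026).

[KS] E. Kasner, F. Supnick, The Apollonian packing of circles, *Proc. Nat. Acad. Sci. USA* 29 (1943).

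[LP] L. Levine, Y. Peres, Strong spherical asymptotics for rotor-router aggregation and the divisible sandpile, *Potential Anal.* 30 (2009).

[LPS16] L. Levine, W. Pegden, C. K. Smart, Apollonian structure in the Abelian sandpile, *Geom. Funct. Anal.* 26 (2016).

[LPS17] L. Levine, W. Pegden, C. K. Smart, The Apollonian structure of integer superharmonic matrices, *Ann. of Math.* 186 (2017).

[MS] D. McDuff, D. Salamon, *J-holomorphic Curves and Symplectic Topology*, 2nd ed., AMS, 2012.

[O] S. Ostojic, Patterns formed by addition of grains to only one site of an abelian sandpile, *Physica A* 318 (2003).

[PS13] W. Pegden, C. K. Smart, Convergence of the Abelian sandpile, *Duke Math. J.* 162 (2013).

[PS20] W. Pegden, C. K. Smart, Stability of patterns in the Abelian sandpile, *Ann. Henri Poincaré* 21 (2020).

[Sc] O. Schramm, Transboundary extremal length, *J. Anal. Math.* 66 (1995).

[Sh] Y. Shmalo, Corner angles of sandpile aggregates on a background of holes, preprint (2026).
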